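# Uniform Lyapunov exponents are detected at one point of the pressure function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng, Lo and Shen proved that an irreducible or positively irreducible tuple of matrices has a uniform Lyapunov exponent modulo 0 if and only if its pressure $P$ is affine on an interval. We prove that $P$ is always real analytic for such tuples, and that $P''(q)=0$ at a single $q>0$ already forces uniformity. We extend this to products of several matrix norms. We then remove all irreducibility and invertibility assumptions by a finite decomposition theorem. As applications, we extend the Bochi–Morris finiteness theorem for equilibrium states to singular matrices, and answer Fraser's question on the piecewise analyticity of the singular value pressure.

## 1. Introduction

### 1.1 Previous results

Let $\mathbf M=(M_i)_{i\in\mathcal A}$ be a finite tuple of real $d\times d$ matrices. For a word $I=i_1\cdots i_n$ put $M_I=M_{i_1}\cdots M_{i_n}$, and let

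$$P(q)=\lim_{n\to\infty}\frac1n\log\sum_{|I|=n}\|M_I\|^q,\qquad q>0 .$$

The tuple has a *uniform Lyapunov exponent modulo 0* if there are $C>0$ and $\lambda\in\mathbb R$ with $C^{-1}e^{\lambda|I|}\le\|M_I\|\le Ce^{\lambda|I|}$ whenever $M_I\ne0$. To my knowledge, the best previous results are the following.

* **Uniformity.** For irreducible or positively irreducible tuples, Feng, Lo and Shen [FLS] proved that uniformity is equivalent to $P(2)+P(6)=2P(4)$, and to $P$ being affine on some interval. They noted that quasi-multiplicativity, defined below, suffices. Related earlier work is in [PV, Mo].
* **Regularity.** For those tuples $P$ is differentiable [FL, FK]. Guivarc'h and Le Page [GL] proved analyticity for invertible, strongly irreducible, proximal tuples. Hautecœur [Ha] proved it for proximal tuples that are irreducible on $\mathbb C^d$, allowing singular matrices.
* **Several norms.** For invertible matrices, Bochi and Morris [BM] proved that products of powers of norms have finitely many ergodic equilibrium states. For singular matrices, [FK] covers one norm, and hence rational exponents by taking tensor powers.
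* **Singular value pressure.** Fraser [Fr] proved piecewise analyticity for invertible triangular matrices and asked whether it holds for all invertible tuples. See [JM] for planar cone-preserving tuples.

These results do not give analyticity under the hypotheses of [FLS]. Also, analyticity together with the criterion of [FLS] would still allow $P''$ to have isolated zeros.

### 1.2 Setting

A *family* $\mathbf A$ consists of linear endomorphisms $A_{i,j}$ of nonzero Euclidean spaces $V_j$, for $i\in\mathcal A$ and $1\le j\le m$. Vectors are rows, covectors are columns, and $\|\cdot\|$ is the operator norm. Put $A_{I,j}=A_{i_1,j}\cdots A_{i_n,j}$.

Let $\mathcal L$ be the set of nonempty words $I$ with $A_{I,j}\neq0$ for all $j$. For $I\in\mathcal L$ define

$$a(I)=(\log\|A_{I,j}\|)_{j=1}^m,\qquad \Phi_q(I)=e^{q\cdot a(I)} .$$

Set $\Phi_q=1$ on the empty word and $\Phi_q=0$ on all remaining words. For $q\in[0,\infty)^m$ let

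$$Z_n(q)=\sum_{|I|=n}\Phi_q(I),\qquad P(q)=\lim_n\tfrac1n\log Z_n(q).$$

The family is *quasi-multiplicative* (QM) if $\mathcal L\ne\emptyset$ and there are $c>0$ and a finite set $F$ of words such that

$$\forall I,J\in\mathcal L\ \ \exists K\in F\ \ \forall j:\qquad \|A_{IKJ,j}\|\ge c\|A_{I,j}\|\,\|A_{J,j}\|. \tag{1}$$

For $m=1$ this is the condition in [FLS, §9]. It holds for every nonzero irreducible tuple and every positively irreducible tuple.

The space of *uniform directions* is

$$\mathcal U(\mathbf A)=\Big\{u\in\mathbb R^m:\ \sup_{I\in\mathcal L}\big|u\cdot a(I)-\lambda|I|\big|<\infty\text{ for some }\lambda\in\mathbb R\Big\}.$$

For $m=1$, uniformity modulo 0 means $\mathcal U=\mathbb R$.

A QM family has a unique equilibrium state $\nu_q$ on $\mathcal A^{\mathbb N}$ (see §2). We write $\omega|n$ for the first $n$ letters of a sequence $\omega$.

### 1.3 New results

**Theorem 1.** *Let $\mathbf M$ be a nonzero tuple that is irreducible, positively irreducible, or merely QM. Then $P$ is real analytic on $(0,\infty)$. For any one fixed $q>0$, the following are equivalent:*

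1. *$\mathbf M$ has a uniform Lyapunov exponent modulo 0.*
2. *$P''(q)=0$.*
3. *For some constants $b_n$, $(\log\|M_{\omega|n}\|-b_n)/\sqrt n\to0$ in $\nu_q$-probability along a subsequence.*

*In particular, either $P$ is affine or $P''>0$ everywhere on $(0,\infty)$.*

Theorem 1 follows at once from the case $m=1$ of the next result.

**Theorem 2.** *Let $\mathbf A$ be a QM family.*

*(a) $P$ is real analytic on $(0,\infty)^m$, and $\ker D^2P(q)=\mathcal U(\mathbf A)$ at every point of this set.*

*(b) For every such $q$, the vector $(a(\omega|n)-n\nabla P(q))/\sqrt n$ converges in law under $\nu_q$ to the centred Gaussian with covariance $D^2P(q)$.*

*(c) For $q$ with positive even integer entries, let $\rho_q$ be the spectral radius of $\sum_i\bigotimes_jA_{i,j}^{\otimes q_j}$. If $u\in\mathbb Z^m$ and $q\pm2u$ have positive entries, then $u\in\mathcal U(\mathbf A)$ if and only if $\rho_{q-2u}\,\rho_{q+2u}=\rho_q^2$.*

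The criterion of [FLS] is part (c) with $m=1$, $q=4$, $u=1$.

**Theorem 3.** *Let $\mathbf A$ be any family with $P\not\equiv-\infty$ on $(0,\infty)^m$. There are finitely many QM families $\mathbf A^b$, with alphabets $\mathcal A_b$, pressures $P_b$ and equilibrium states $\nu_{b,q}$, and maps $\pi_b:\mathcal A_b\to\mathcal A$, such that for every $q\in(0,\infty)^m$:*

*(a) $P(q)=\max_bP_b(q)$.*

*(b) The ergodic equilibrium states of $\mathbf A$ at $q$ are exactly the images $(\pi_b)_*\nu_{b,q}$ with $P_b(q)=P(q)$.*

*(c) Suppose $u\in\mathbb R^m$ satisfies*

$$\liminf_{t\to0}t^{-2}\big(P(q+tu)+P(q-tu)-2P(q)\big)=0.$$

*Then $u\in\mathcal U(\mathbf A^b)$ whenever $P_b(q)=P(q)$, and $t\mapsto P(q+tu)$ is affine near $0$.*

**Theorem 4.** *If all $A_{i,j}$ are invertible, the families in Theorem 3 can be chosen so that each $P_b$ extends real analytically to a neighbourhood of every point of $[0,\infty)^m$.*

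Applications are given in §6.

The transfer operator method in §3 comes from [GL, Ha], and the exterior power reduction is classical for groups [BQ]. Lemma 5 is in the spirit of a lemma of W. Huang in [FLS]. It lets us use the method without irreducibility.

Invariant finite unions of subspaces, used in §4, appear in [BM] and in the theory of weighted automata [BS]. The new step there is a dichotomy between a system and its dual, which handles singular matrices.

## 2. A pressure gap

For a submultiplicative function $\Phi\geq0$ on words, with value 1 on the empty word, let $P(\Phi)=\inf_n\frac1n\log\sum_{|I|=n}\Phi(I)$. We use two published results.

**Variational principle** [CFH]. $P(\Phi)$ is the supremum, over ergodic shift-invariant probability measures $\mu$, of

$$h(\mu)+\lim_n\frac1n\int\log\Phi(\omega|n)\,d\mu.$$

Invariant measures attaining this value are the *equilibrium states*.

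**Gibbs property** [F11, Theorem 5.5]. Suppose that $\Phi$ is positive on some nonempty word. Suppose also that $\max_{K\in F}\Phi(IKJ)\ge c\Phi(I)\Phi(J)$ for all $I,J$, with $F$ finite and $c>0$. Then $P(\Phi)$ is finite, there is a unique equilibrium state $\nu$, it is ergodic, and

$$C^{-1}\nu[I]\le e^{-|I|P(\Phi)}\Phi(I)\le C\nu[I]. \tag{2}$$

In particular, a QM family satisfies

$$e^{nP(q)}\le Z_n(q)\le C_qe^{nP(q)},\qquad q\in[0,\infty)^m. \tag{3}$$

**Lemma 5.** *Let $\Phi$ satisfy the hypotheses of the Gibbs property. Let $0\le\Psi\le\Phi$ be submultiplicative, with $\inf\{\Psi(I)/\Phi(I):\Phi(I)>0\}=0$. Then $P(\Psi)<P(\Phi)$.*

*Proof.* Multiplying both functions by $e^{-|I|P(\Phi)}$, we may assume $P(\Phi)=0$. Put $D=\max_{K\in F}\Phi(K)$ and choose $\varepsilon>0$ with $C^2D\varepsilon/c<1$. Choose $J$ with $\Phi(J)>0$ and $\Psi(J)\le\varepsilon\Phi(J)$. Call a word $I$ *bad* if $\Psi(I)\le(D\varepsilon/c)\Phi(I)$.

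Given $I$, take $K\in F$ with $\Phi(IKJ)\ge c\Phi(I)\Phi(J)$. Then $\Psi(IKJ)\le D\varepsilon\Phi(I)\Phi(J)$, so $IKJ$ is bad. By (2), $\nu[IKJ]\ge cC^{-2}\Phi(J)\nu[I]$.

Thus, after any prefix, a bad prefix occurs within a bounded number of steps with conditional probability bounded below. Hence the probability $\delta_n$ that no prefix of length at most $n$ is bad tends to 0.

Split words at their shortest bad prefix $I'$, if they have one. The cylinders $[I']$ are disjoint, so (2) gives

$$\sum_{|I|=n}\Psi(I)\le C\delta_n+\sum_{I'}\Psi(I')\sum_{|I''|=n-|I'|}\Phi(I'')\le C\delta_n+C^2D\varepsilon/c .$$

This is less than 1 for large $n$, so $P(\Psi)<0$. ∎

## 3. Proof of Theorem 2

Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. For $T\neq0$ put

$$\gamma(T)=\sigma_2(T)/\sigma_1(T)=\|\wedge^2T\|/\|T\|^2,$$

with $\gamma=0$ in dimension one.

### Step 1. Reduction to the proximal case

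Let $r_j\le\dim V_j$ be the largest $r$ with $\inf_{I\in\mathcal L}\sigma_r(A_{I,j})/\sigma_1(A_{I,j})>0$. Replace $A_{i,j}$ by $\wedge^{r_j}A_{i,j}$.

This preserves $\mathcal L$ and replaces $a_j(I)$ by $r_ja_j(I)+O(1)$. The new family is therefore QM, and statements (a) and (b) for the two families are equivalent under the substitution $q_j\mapsto q_j/r_j$. Since $\gamma(\wedge^rT)=\sigma_{r+1}(T)/\sigma_r(T)$, we may assume

$$\inf_{I\in\mathcal L}\gamma(A_{I,j})=0\quad\text{for every }j. \tag{4}$$

### Step 2. The limit set

Let $X=\prod_j\mathbb P(V_j)$, with points represented by unit vectors. Give it the metric $d(x,y)=\max_jd(x_j,y_j)$, where $d(x_j,y_j)=\|x_j\wedge y_j\|$. We say that $x\cdot I=([x_jA_{I,j}])_j$ is *defined* if all $x_jA_{I,j}$ are nonzero.

Let $\mathcal B$ be the closure of $\{(A_{I,j}/\|A_{I,j}\|)_j:I\in\mathcal L\}$. As $F$ is finite, (1) passes to limits: for $B,B'\in\mathcal B$ there is $K\in F$ with $\|B_jA_{K,j}B'_j\|\ge c$ for all $j$. The componentwise normalisation of this product lies in $\mathcal B$.

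By (4), for each $j$ some element of $\mathcal B$ has $j$th component of rank one. Joining $m$ such elements as above gives one whose components all have rank one.

Let $\Omega\subset X$ be the set of images $(V_jB_j)_j$ of all elements of $\mathcal B$ with this property. It is nonempty and compact, and satisfies the following.

* **Invariance.** If $x\in\Omega$ and $x\cdot I$ is defined, then $x\cdot I\in\Omega$. Indeed, if $x$ is the image of $B$, the normalisation of $(B_jA_{I,j})_j$ lies in $\mathcal B$.
* **Norm comparison.** For $x\in\Omega$ and $I\in\mathcal L$ there is $K\in F$ with
$$\|x_jA_{KI,j}\|\ge c\|A_{I,j}\|\quad\text{for all }j. \tag{5}$$
This holds because $\|B_jT\|=\|x_jT\|$ for every $T$.
* **Minimality.** Every orbit in $\Omega$ is dense. Indeed, let $y\in\Omega$ be the image of $B'$, the limit of the normalised products along words $I_n$. Along a subsequence, a single $K$ satisfies (5) for $x$ and $I_n$. Then $x_jA_{K,j}B'_j\ne0$ for all $j$, so $x\cdot KI_n\to y$.

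### Step 3. The transfer operator

Fix $q\in(0,\infty)^m$ and $0<\alpha\le1$ with $2\alpha<\min_jq_j$. Let $C^\alpha(\Omega)$ be the space of complex Hölder functions, with norm $\|f\|_\infty+[f]_\alpha$.

For $z\in\mathbb C^m$ with $s_j=\operatorname{Re}z_j>2\alpha$, put

$$w_I^z(x)=\prod_j\|x_jA_{I,j}\|^{z_j},\qquad L_zf(x)=\sum_{i\in\mathcal A}w_i^z(x)f(x\cdot i).$$

Weights and terms are zero when $x\cdot I$ is undefined. Then $L_z^nf(x)=\sum_{|I|=n}w^z_I(x)f(x\cdot I)$.

As in [Ha], for $I\in\mathcal L$ we have

$$|w_I^z(x)f(x\cdot I)-w_I^z(y)f(y\cdot I)|\le\Phi_s(I)\Big(C_z\|f\|_\infty+[f]_\alpha\sum_j\gamma(A_{I,j})^\alpha\Big)d(x,y)^\alpha, \tag{6}$$

with $C_z$ locally bounded in $z$.

To prove (6), scale so that all $\|A_{I,j}\|=1$, and put $t_j=\min(\|x_jA_{I,j}\|,\|y_jA_{I,j}\|)$. The two norms differ by at most $2d(x,y)$. The function $t\mapsto t^{z_j}$ is $\alpha$-Hölder on $[0,1]$ with constant $|z_j|/\alpha$. So replacing both weights by $\prod_jt_j^{z_j}$ costs at most $C_z\|f\|_\infty d(x,y)^\alpha$.

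If some $t_j=0$, nothing remains. Otherwise

$$d(x\cdot I,y\cdot I)\le\max_j\gamma(A_{I,j})\,t_j^{-2}\,d(x,y),$$

and $t_j^{-2\alpha}\prod_lt_l^{s_l}\le1$ for each $j$. This proves (6).

Thus $L_z$ is a locally bounded family of operators on $C^\alpha(\Omega)$. Each function $z\mapsto L_zf(x)$ is holomorphic, so Cauchy's formula shows that $z\mapsto L_z$ is holomorphic in operator norm.

The function

$$\Psi_j(I)=\Phi_q(I)\gamma(A_{I,j})^\alpha=\|A_{I,j}\|^{q_j-2\alpha}\|\wedge^2A_{I,j}\|^\alpha\prod_{l\ne j}\|A_{I,l}\|^{q_l}$$

is submultiplicative on nonempty words. By (4) and Lemma 5, $P(\Psi_j)<P(q)$.

Put $L=e^{-P(q)}L_q$. Summing (6) and using (3), we obtain $\theta<1$ and $C$ such that for all $n$,

$$\|L^nf\|_\infty\le C\|f\|_\infty,\qquad[L^nf]_\alpha\le C\theta^n[f]_\alpha+C\|f\|_\infty. \tag{7}$$

### Step 4. Analyticity

By (7), $L$ is power bounded. The unit ball of $C^\alpha(\Omega)$ is compact in the uniform norm. Hennion's theorem [He] says that this compactness and (7) bound the essential spectral radius of $L$ by $\theta$.

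Let $p$ be the maximal length of a word in $F$. By (5), for all $x\in\Omega$ and $n\geq1$,

$$L_q^n1(x)\le Z_n(q)\le c^{-\sum_jq_j}\sum_{t=0}^pL_q^{n+t}1(x). \tag{8}$$

The Cesàro averages of $L^n1$ are bounded in $C^\alpha$, so a subsequence converges uniformly to some $h\in C^\alpha(\Omega)$ with $Lh=h$. By (3) and (8), $h>0$.

Define

$$p_I(x)=e^{-|I|P(q)}\,w_I^q(x)\frac{h(x\cdot I)}{h(x)},\qquad Qf(x)=\sum_ip_i(x)f(x\cdot i).$$

Then $Q$ is a Markov operator preserving continuous functions, and $p_i(x)>0$ exactly when $x\cdot i$ is defined.

If $f$ is real and $Lf=f$, then $Q(f/h)=f/h$. The set where $f/h$ is maximal is closed and invariant, so by minimality it is $\Omega$. Hence $\ker(L-1)=\mathbb Ch$. Power boundedness excludes Jordan blocks. So 1 is an isolated, algebraically simple eigenvalue of $L$.

Analytic perturbation theory gives holomorphic $\kappa(z)$ and $h_z$ near $q$ with

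$$L_zh_z=\kappa(z)h_z,\qquad \kappa(q)=e^{P(q)},\qquad h_q=h.$$

Take $h_z$ to be the Riesz projection of $h$. For real $z$ near $q$, both $h_z$ and $\kappa(z)$ are then real and positive. So $L_z^n1$ is comparable to $\kappa(z)^n$, uniformly in $n$. Applying (8) at $z$ gives $P(z)=\log\kappa(z)$. Thus $P$ is analytic near $q$.

### Step 5. The Hessian

Let $\eta$ be a $Q$-stationary probability measure on $\Omega$. Its support is invariant, because $p_i$ and $x\mapsto x\cdot i$ are continuous on the open set where $p_i>0$. By minimality, $\eta$ has full support.

Fix $u\in\mathbb R^m$ and put $\lambda=u\cdot\nabla P(q)$. Let $g_1,g_2\in C(\Omega)$ be the first two derivatives of $\log h_{q+tu}$ at $t=0$. Write $\beta(x,I)=(\log\|x_jA_{I,j}\|)_j$. Whenever $x\cdot i$ is defined, set

$$\ell_i(x)=u\cdot\beta(x,i)-\lambda+g_1(x\cdot i)-g_1(x).$$

Differentiate twice at $t=0$ the identity

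$$\sum_ie^{-P(q+tu)}w_i^{q+tu}(x)\,\frac{h_{q+tu}(x\cdot i)}{h_{q+tu}(x)}=1.$$

The set of nonzero terms does not depend on $t$, and we get

$$\sum_ip_i(x)\ell_i(x)^2=D^2P(q)(u,u)-Qg_2(x)+g_2(x).$$

So the left side is a continuous nonnegative function with $\eta$-integral $D^2P(q)(u,u)$.

Suppose $D^2P(q)(u,u)=0$. Since $\eta$ has full support, $\ell_i(x)=0$ whenever $x\cdot i$ is defined. Telescoping gives

$$\big|u\cdot\beta(x,J)-\lambda|J|\big|\le2\|g_1\|_\infty\quad\text{whenever }x\cdot J\text{ is defined}.$$

Given $I\in\mathcal L$, take $J=KI$ as in (5). Then $\beta(x,KI)=a(I)+O(1)$, uniformly in $I$. Therefore $u\in\mathcal U(\mathbf A)$.

Conversely, if $u\in\mathcal U(\mathbf A)$ with constant $\lambda$, then $P(q+tu)=P(q)+\lambda t$, so $D^2P(q)(u,u)=0$. The Hessian is positive semidefinite, so (a) follows.

For (c), put $N_i=\bigotimes_jA_{i,j}^{\otimes q_j/2}$, using the original family. Then $Z_n(q)=\sum_{|I|=n}\|N_I\|^2$. Its growth rate is the spectral radius of $\sum_iN_i\otimes N_i$ [Z], so $P(q)=\log\rho_q$. By (a), $P$ is affine along $u$ if $u\in\mathcal U(\mathbf A)$, and strictly convex along $u$ otherwise. This proves (c).

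### Step 6. The central limit theorem

Let $\Pr_x$ be the measure on $\mathcal A^{\mathbb N}$ with $\Pr_x[I]=p_I(x)$, and let $E_x$ denote its expectation. The measure $\int\Pr_x\,d\eta(x)$ is shift invariant, and it is at most $C\nu_q$ by (2). By ergodicity it equals $\nu_q$.

Put $z=q+\mathrm iu/\sqrt n$. The norm of $L_z^n$ on $C(\Omega)$ is at most $C\kappa(q)^n$, and $h_z\to h$ uniformly. So, uniformly in $x$,

$$E_x\,e^{\mathrm iu\cdot\beta(x,\omega|n)/\sqrt n}=\frac{L_z^nh(x)}{\kappa(q)^nh(x)}=\Big(\frac{\kappa(z)}{\kappa(q)}\Big)^n\frac{h_z(x)}{h(x)}+o(1).$$

Taylor expansion of $\log\kappa$ gives the asserted limit law with $\beta(x,\omega|n)$ in place of $a(\omega|n)$. Finally, (3) and the definition of $p_I$ give

$$\Pr\nolimits_x\big(\|x_jA_{\omega|n,j}\|\le\delta\|A_{\omega|n,j}\|\big)\le C\delta^{q_j}.$$

Hence $a(\omega|n)-\beta(x,\omega|n)$ is bounded in probability, uniformly in $x$. Integrating against $\eta$ proves (b). ∎

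## 4. Proof of Theorem 3

### 4.1 Systems and covers

A *system* $S$ consists of a finite directed multigraph, nonzero Euclidean spaces $V_{v,1},\dots,V_{v,m}$ at each vertex $v$, and linear maps $A_{e,j}:V_{v,j}\to V_{w,j}$ for each edge $e:v\to w$.

A family is a system with one vertex. Conversely, a system defines a family on the spaces $\bigoplus_vV_{v,j}$, whose alphabet is the edge set, by extending the maps by zero. The *dual* system has reversed edges and transposed maps.

Put $X_v=\prod_j\mathbb P(V_{v,j})$ and $X_v^*=\prod_j\mathbb P(V_{v,j}^*)$.

We identify invariant measures with their two-sided extensions. For an ergodic measure $\mu$ on bi-infinite paths, let $\chi(S,\mu)\in[-\infty,\infty)^m$ be the vector of top Lyapunov exponents of the $m$ cocycles. Call $\mu$ *live* if all of them are finite. In that case $\mu[I]>0$ implies $I\in\mathcal L$.

A *reduction* of $S$ is a system $S'$ with a graph homomorphism $\pi:S'\to S$ such that, for some constant $C$:

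* every finite path has at most $C$ lifts;
* $\|A'_{I,j}\|\le C\|A_{\pi I,j}\|$ for all paths $I$ of $S'$ and all $j$.

These conditions give $P_{S'}\le P_S$. The first also gives $h(\pi_*\mu')=h(\mu')$, because the entropies of $n$-blocks differ by at most $\log C$.

The reduction *carries* $\mu$ if some ergodic $\mu'$ satisfies $\pi_*\mu'=\mu$ and $\chi(S',\mu')=\chi(S,\mu)$. A *cover* of $S$ is a finite collection of reductions such that each live measure is carried by one of them. Covers can be composed and dualised.

Call $S$ *jointly irreducible* if for all vertices $v,w$ and all $x\in X_v$, $y\in X_w^*$, there is a path $K:v\to w$ with $\prod_jx_jA_{K,j}y_j\ne0$. The empty path is allowed when $v=w$.

**Lemma 6.** *A jointly irreducible system with $\mathcal L\ne\emptyset$ is QM.*

*Proof.* By compactness, there are a finite set $F$ of paths and $c>0$ such that, for all unit representatives $x,y$, some $K\in F$ has $|x_jA_{K,j}y_j|\ge c$ for all $j$.

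Given $I,J\in\mathcal L$, take unit vectors $x'_j$ and unit covectors $y'_j$ with $\|x'_jA_{I,j}\|=\|A_{I,j}\|$ and $\|A_{J,j}y'_j\|=\|A_{J,j}\|$. Applying the preceding bound to the directions of $x'_jA_{I,j}$ and $A_{J,j}y'_j$ gives (1). ∎

We also need a standard fact (compare [FK]).

**Lemma 7.** *Over an ergodic invertible base $T$, the top exponent of a bounded block triangular cocycle is the maximum of the top exponents of its diagonal blocks.*

*Proof.* It suffices to treat two blocks, and the lower bound is clear. Let $t$ exceed both diagonal exponents. By Kingman's theorem for $T$ and $T^{-1}$, there is an almost surely finite $R(\omega)$ such that diagonal products of any length $k$, starting or ending at time 0, have norm at most $R(\omega)e^{tk}$.

Expanding the off-diagonal block bounds the product of length $n$ by $C(n+1)R(\omega)R(T^n\omega)e^{tn}$. By recurrence, $R(T^n\omega)$ is bounded along a subsequence. So the top exponent is at most $t$. ∎

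### 4.2 Splitting along boxes

A *box* in $X_v$ is a set $\prod_j\mathbb P(W_j)$, where the $W_j\subset V_{v,j}$ are nonzero subspaces. We use two elementary facts.

* A box contained in a finite union of boxes is contained in one of them. This is because a real vector space is not a finite union of proper subspaces.
* Any collection of equations $\prod_jz_jc_j=0$, with given covectors $c_j$, defines a finite (possibly empty) union of boxes. This is clear for one equation, and hence for finitely many. The equations are linear in $z_1\otimes\cdots\otimes z_m$, so finitely many always suffice.

The *size* of a vertex $v$ is $\sum_j\dim V_{v,j}$. The *complexity* of a system is the sequence counting its vertices of each size. Order complexities lexicographically, comparing the largest sizes first. This order is well founded. Complexity decreases if one or more vertices are each replaced by finitely many, possibly zero, vertices of smaller size.

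Call a collection of sets $Y_v\subset X_v$ *invariant* if $z\cdot e\in Y_w$ whenever $z\in Y_v$, $e:v\to w$, and $z\cdot e$ is defined. Say that $\mu$ *survives in* $Y$ if, for every path $I$ with $\mu[I]>0$, there is a point $z$ of $Y$ at the initial vertex of $I$ with $z\cdot I$ defined.

**Lemma 8.** *Let $Y$ be an invariant collection of finite unions of boxes, with $Y_v\ne X_v$ for some $v$. Then there are finitely many reductions of $S$, each of smaller complexity, that together carry all live measures surviving in $Y$.*

*Proof.* Form a graph whose vertices are the pairs $(v,W)$, with $W$ a maximal box of $Y_v$. Suppose that $e:v\to w$ satisfies $W_jA_{e,j}\ne0$ for all $j$. The box $\prod_j\mathbb P(W_jA_{e,j})$ lies in $Y_w$. Choose one maximal box $W'$ containing it, and draw one edge $(v,W)\to(w,W')$ over $e$. A lift of a path is determined by its initial vertex, so the number of lifts is bounded.

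For $\epsilon\in\{0,1\}^m$, define a system $S_\epsilon$ on this graph. Its $j$th space at $(v,W)$ is $W_j$ if $\epsilon_j=0$, and $V_{v,j}/W_j$ if $\epsilon_j=1$. Use the induced maps and norms, and delete every vertex at which some space is zero. Each $S_\epsilon$ is a reduction of $S$.

If $Y_v=X_v$, at most one vertex lies over $v$, and it has the same size. If $Y_v\ne X_v$, every box of $Y_v$ has $0\ne W_j\ne V_{v,j}$ for some $j$, so all vertices over $v$ have smaller size. Thus each $S_\epsilon$ has smaller complexity than $S$.

Let $\mu$ be live and survive in $Y$. Every path of positive measure lifts to the graph of pairs $(v,W)$: start at a maximal box containing a point $z$ with $z\cdot I$ defined. By compactness, every point of $\operatorname{supp}\mu$ lifts. So $\mu$ has an invariant lift, and hence an ergodic lift $\mu'$.

Over $\mu'$ the subspaces $W_j$ are invariant. By Lemma 7, for each $j$ either the restriction or the quotient has exponent $\chi_j(S,\mu)$. Choose $\epsilon_j$ accordingly. These exponents are finite, so $\mu'$ gives no mass to deleted vertices. Hence $S_\epsilon$ carries $\mu$. ∎

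**Proposition 9.** *Every system has a cover by jointly irreducible systems.*

*Proof.* By induction on complexity, it suffices to cover a system that is not jointly irreducible by systems of smaller complexity. Let $x\in X_{v_0}$ and $y\in X_{w_0}^*$ witness the failure of joint irreducibility. Define

$$Y_v=\Big\{z\in X_v:\ \prod_jz_jA_{K,j}y_j=0\text{ for all paths }K:v\to w_0\Big\},$$

$$Y_v^*=\Big\{\xi\in X_v^*:\ \prod_jz_j\xi_j=0\text{ for all }z\in Y_v\Big\}.$$

These are finite unions of boxes. The collection $Y$ is invariant, and consequently $Y^*$ is invariant for the dual system. The empty path shows that $Y_{w_0}\ne X_{w_0}$. Since $x\in Y_{v_0}$, we also have $Y_{v_0}^*\ne X_{v_0}^*$.

So Lemma 8 applies to $Y$ in $S$ and to $Y^*$ in the dual. It remains to show that if a live measure $\mu$ does not survive in $Y$, then its time reversal survives in $Y^*$.

Take a path $I$ with $\mu[I]>0$ such that $z\cdot I$ is undefined for every $z$ in $Y$ at the initial vertex of $I$. Let $J$ be any path with $\mu[J]>0$. By ergodicity there is $K$ with $\mu[JKI]>0$. Since $\mu$ is live, there are covectors $y'_j$ with $A_{JKI,j}y'_j\ne0$ for all $j$.

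By the choice of $I$, the point $([A_{I,j}y'_j])_j$ belongs to $Y^*$. By invariance, so does $\xi=([A_{KI,j}y'_j])_j$. This point lies at the terminal vertex of $J$, and $A_{J,j}\xi_j\ne0$ for all $j$. This is the required survival. ∎

### 4.3 Completion of the proof

Apply Proposition 9 to $\mathbf A$. Discard the systems with $\mathcal L=\emptyset$, which carry no live measure. By Lemma 6 the others define QM families $\mathbf A^b$, and $P_b\le P$.

Every live $\mu$ has an ergodic lift to some $\mathbf A^b$ with the same entropy and exponents. Therefore $h(\mu)+q\cdot\chi(\mathbf A,\mu)\le\max_bP_b(q)$, and the variational principle gives (a).

An ergodic equilibrium state $\mu$ is live. Its lift shows that $P_b(q)=P(q)$ for the corresponding $b$, and the lift equals $\nu_{b,q}$ by uniqueness. Conversely, projection preserves ergodicity and entropy and does not decrease exponents. So $(\pi_b)_*\nu_{b,q}$ is an ergodic equilibrium state whenever $P_b(q)=P(q)$. This proves (b).

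For (c), suppose $P_b(q)=P(q)$. The second difference of $P$ at $q$ is at least that of $P_b$. Hence $D^2P_b(q)(u,u)=0$, and $u\in\mathcal U(\mathbf A^b)$ by Theorem 2. Near $t=0$, the function $P(q+tu)-P(q)$ is therefore a maximum of finitely many linear functions. The hypothesis forces their slopes to agree. ∎

## 5. Proof of Theorem 4

When $q_j=0$, the function $\Psi_j$ of Step 3 need not be submultiplicative. We choose a better cover, and then prove (7) by adapting the martingale argument of Guivarc'h–Raugi and Guivarc'h–Le Page [GR, GL].

### Step A. Choice of cover

Put $A_i=(A_{i,j})_j\in\prod_jGL(V_j)$. The real Zariski closure $G$ of the semigroup they generate is a group. Its identity component $H$ is normal, has finite index, and is irreducible in the Zariski topology (see [BQ]).

Take $G/H$ as vertex set, with representatives $g_v$. For each $v$ and $i$, draw an edge labelled $i$ from $v$ to $w=vA_i$, and attach to it the element $g_vA_ig_w^{-1}\in H$. The semigroup is dense in each coset of $H$. So for any $v,w$, the products along paths from $v$ to $w$ are Zariski dense in $H$.

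Irreducible algebraic representations $R_j:H\to GL(U_j)$, $1\le j\le m$, define a system on this graph. Call it an *$H$-system*. It is jointly irreducible, because each $g\mapsto x_jR_j(g)y_j$ is a nonzero regular function on $H$, and hence so is their product.

Every sequence of letters lifts to this graph. By Lemma 7, the $H$-systems formed from composition factors of the $H$-modules $V_j$ cover $\mathbf A$. The argument of §4.3 applies to this cover. It therefore suffices to extend the pressure of an $H$-system.

We may further assume (4). To see this, apply Step 1 to obtain a QM system with representations $\wedge^{r_j}R_j$ that satisfies (4). It is covered by the $H$-systems of its composition factors. One of these, say $(R_j')$, has the same pressure at $(1,\dots,1)$.

Since $\|R'_j\|\le\|\wedge^{r_j}R_j\|$ for each $j$, Lemma 5 shows that these two norms are uniformly comparable along paths, for each $j$. Also $\sigma_2(R'_j)\le\sigma_2(\wedge^{r_j}R_j)$. So $(R'_j)$ satisfies (4), and its pressure is the original one after rescaling the variables.

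Now form $\Omega$ as in Step 2. Each $x\in\Omega$ lies at a single vertex, and points at different vertices are at distance 1. The point $x\cdot I$ is defined exactly for the paths $I$ leaving the vertex of $x$. By invertibility, $z\mapsto L_z$ is entire on $C^\alpha(\Omega)$ for every $\alpha\in(0,1]$.

Fix $q\in[0,\infty)^m$. Use (3) and the proof of (6) with $f=1$, omitting the factors with $q_j=0$. For all small $\alpha>0$ this gives

$$e^{-nP(q)}\sum_{|I|=n}|w_I^q(x)-w_I^q(y)|\le Cd(x,y)^\alpha. \tag{9}$$

Together with (8), this yields $h>0$, $p_I$ and $\Pr_x$ as before.

Fix $j$ with $\dim U_j\ge2$, and write $B_I\in GL(U_j)$ for the $j$th product along a path $I$.

### Step B. Harmonic measures

Fix a nonzero covector $\xi_0$, and consider the measures

$$\frac1N\sum_{n<N}e^{-nP(q)}\sum_{|I|=n}w_I^q(x)\,\delta_{[B_I\xi_0]}$$

on $\mathbb P(U_j^*)$. By (9) they are equicontinuous in $x$ for the total variation norm. Refine the subsequence defining $h$ so that they converge weakly for all $x$, and divide the limits by $h(x)$. We obtain probability measures $\zeta_x$, continuous in total variation, with

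$$\zeta_x=\sum_{|I|=n}p_I(x)\,B_I\zeta_{x\cdot I}\quad\text{for all }n. \tag{10}$$

*Every $\zeta_x$ vanishes on proper subspaces.* Suppose not. Let $k<\dim U_j$ be the least dimension of a subspace charged by some $\zeta_x$, and put

$$t=\sup\{\zeta_x(\mathbb PW):x\in\Omega,\ \dim W=k\}.$$

Distinct $k$-dimensional subspaces meet in null sets, so for each $x$ only finitely many have mass at least $t/4$. By continuity and compactness, only finitely many have mass at least $t/2$ for some $x$. So the supremum is attained, say at $(x,W)$.

By (10), it is also attained at $(x\cdot I,B_I^{-1}W)$ for every path $I$ leaving the vertex of $x$. Thus $B_I^{-1}W$ takes finitely many values. By Zariski density and the irreducibility of $H$, the subspace $R_j(g)^{-1}W$ does not depend on $g\in H$. This contradicts the irreducibility of $R_j$.

It follows that $T\zeta_x$ is defined for every nonzero matrix $T$, and is weakly continuous in $(T,x)$.

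### Step C. Almost sure contraction

Put $x^{(n)}=x\cdot(\omega|n)$. By (10), $\mu_n=B_{\omega|n}\zeta_{x^{(n)}}$ is a measure-valued martingale under $\Pr_x$. It converges almost surely to a measure $\mu_\infty$ with mean $\zeta_x$.

For continuous real $f$ and fixed $l$, orthogonality of martingale increments gives $\sum_nE_x(\mu_{n+l}(f)-\mu_n(f))^2<\infty$. Hence almost surely, for every path $J$ and every $f$ in a countable dense set,

$$p_J(x^{(n)})\Big((B_{\omega|n}B_J\zeta_{x^{(n)}\cdot J})(f)-\mu_n(f)\Big)^2\to0 .$$

Let $(T,x')$ be any limit point of $(B_{\omega|n}/\|B_{\omega|n}\|,\,x^{(n)})$. Then

$$TB_J\zeta_{x'\cdot J}=\mu_\infty \tag{11}$$

for every path $J$ leaving the vertex of $x'$, including the empty one.

By (4), there are paths $J_n$ with a common initial vertex such that $B_{J_n}/\|B_{J_n}\|$ tends to a rank one matrix $T_0$. By joint irreducibility, there is a path $K$ from the vertex of $x'$ to that vertex with $TB_KT_0\ne0$. Taking $J=KJ_n$ in (11) and passing to a subsequence shows that $\mu_\infty$ is a Dirac mass $\delta_{\xi(\omega)}$.

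Now $T\zeta_{x'}=\delta_\xi$, and $\zeta_{x'}$ vanishes on proper subspaces. So every limit point $T$ has rank one and column space $\xi$. The law of $\xi$ is $\zeta_x$. Therefore, for each fixed unit vector $y\in U_j$, almost surely

$$\gamma(B_{\omega|n})\to0,\qquad\frac{\|yB_{\omega|n}\|}{\|B_{\omega|n}\|}\to|y\,\xi(\omega)|>0. \tag{12}$$

### Step D. Contraction on average

For a line $[y]$ in a plane $\Pi\subset U_j$, with $\|y\|=1$, set

$$S_n(y,\Pi)=\log\big\|\wedge^2(B_{\omega|n}|_\Pi)\big\|-2\log\|yB_{\omega|n}\|.$$

This is an additive functional of the Markov chain on the compact space of triples $(x,[y],\Pi)$. The transition operator preserves continuous functions, and the increments are continuous. By (12), $S_n\to-\infty$ almost surely from every starting point.

A bounded stationary sequence whose partial sums tend to $-\infty$ almost surely has negative mean [Ke]. So the mean increment is negative for every stationary measure of this chain.

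It follows that $\sup_{x,y,\Pi}E_xS_n\le-1$ for some $n$. Otherwise, choose for each $n$ a starting point with $E_xS_n>-1$ and average the laws of the first $n$ states. A weak limit of these averages would be stationary with nonnegative mean increment.

For distinct lines $y,y'$ spanning $\Pi$,

$$\log\frac{d(yB_{\omega|n},y'B_{\omega|n})}{d(y,y')}=\tfrac12\big(S_n(y,\Pi)+S_n(y',\Pi)\big).$$

For our fixed $n$ this is uniformly bounded. We have $e^t\le1+t+t^2$ for $|t|\le1$, so for all small $\alpha$ the $\alpha$th power of the ratio has expectation at most $1-\alpha/2$. The Markov property then gives $\theta<1$ and $C$ with

$$E_x\,d(yB_{\omega|k},y'B_{\omega|k})^\alpha\le C\theta^kd(y,y')^\alpha\quad\text{for all }k,x,y,y'. \tag{13}$$

This is trivial if $\dim U_j=1$. Choose $\alpha$ and $\theta$ that work for all $j$.

For $x,y\in\Omega$ at the same vertex, (9) and the bound $e^{-kP(q)}w^q_I(x)\le Cp_I(x)$ for $|I|=k$ give

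$$|L^kf(x)-L^kf(y)|\le C[f]_\alpha\,E_x\,d\big(x\cdot(\omega|k),\,y\cdot(\omega|k)\big)^\alpha+C\|f\|_\infty d(x,y)^\alpha.$$

At different vertices the uniform bound on $L^k$ suffices. With (13), this proves (7).

Step 4 now applies unchanged. It gives a real analytic function $\log\kappa$ near $q$ that agrees with $P$ on $[0,\infty)^m$. ∎

## 6. Applications

For integers $0\le k<d$ and $k<s\le k+1$, put $\varphi^s=\sigma_1\cdots\sigma_k\,\sigma_{k+1}^{s-k}$. For $s>d$ put $\varphi^s=|\det|^{s/d}$. Let $\mathcal P(s)$ be the pressure of $I\mapsto\varphi^s(M_I)$.

**Corollary 10.** *Let $\mathbf M$ be any finite tuple of real $d\times d$ matrices.*

*(a) For $0<s\le d$ with $\mathcal P(s)>-\infty$, the number of ergodic equilibrium states of $\varphi^s$ is finite and bounded independently of $s$.*

*(b) On each interval $(k,k+1)$, either $\mathcal P\equiv-\infty$, or $\mathcal P$ is the maximum of finitely many real analytic functions. Each of these is affine or has everywhere positive second derivative.*

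*(c) If the matrices are invertible, $\mathcal P$ is real analytic on $(0,\infty)$ outside a finite set.*

*(d) Suppose that the family $(\wedge^k\mathbf M,\wedge^{k+1}\mathbf M)$ is QM. Then the following are equivalent:*

* *the nonzero values of $\sigma_{k+1}(M_I)$ are uniformly comparable to $e^{\lambda|I|}$ for some $\lambda$;*
* *$\mathcal P''(s)=0$ for one $s\in(k,k+1)$;*
* *$\rho_{(2,6)}\,\rho_{(6,2)}=\rho_{(4,4)}^2$.*

*Proof.* On $(k,k+1)$ we have $\mathcal P(s)=P(k+1-s,\,s-k)$ for the family $(\wedge^k\mathbf M,\wedge^{k+1}\mathbf M)$. At an integer $s$ use the single tuple $\wedge^s\mathbf M$. Parts (a), (b) and (d) follow from Theorems 2 and 3, with $u=(-1,1)$.

In the invertible case, Theorem 4 makes the functions in (b) analytic near the compact interval $[k,k+1]$. Any two of them are then identical or agree at only finitely many points of it. For $s>d$, the function $\mathcal P(s)=\log\sum_i|\det M_i|^{s/d}$ is analytic. This proves (c). ∎

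Part (c) answers Fraser's question affirmatively. Part (a) removes invertibility from the finiteness statement of [BM], though it does not give their explicit bound in terms of the dimension. For singular matrices, we do not exclude phase transitions accumulating at integers.

**Corollary 11.** *Let $\mu$ be a self-similar measure on $\mathbb R$ with common contraction ratio $r$, satisfying the finite type condition of [FLS, §6]. Let $K$ be the self-similar set and $s=\dim_HK$. The $L^q$-spectrum $\tau$ of $\mu$ is real analytic on $(0,\infty)$. It is affine there if $\mu\ll\mathcal H^s|_K$. Otherwise $\tau''(q)<0$ for every $q>0$.*

*Proof.* Feng [F03] constructed a positively irreducible tuple with $\tau(q)=P(q)/\log r$ for $q>0$, and deduced that $\tau$ is differentiable. By [FLS, §6], this tuple has a uniform Lyapunov exponent modulo 0 if and only if $\mu\ll\mathcal H^s|_K$. Apply Theorem 1. ∎
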